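\documentclass[12pt,leqno,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\X{\mathcal X}
\newcommand\e{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Real Characters and Seifert Fibred Dehn Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a one-cusped hyperbolic $3$-manifold with two Dehn fillings that are non-Haken Seifert fibred spaces. We show that if the filling slopes are at distance $\Delta\ge 3$, then they are the ends of a row of $\Delta+1$ consecutive exceptional slopes. For such fillings, Gordon's conjecture on the distance between exceptional slopes therefore follows from the conjectured list of manifolds with seven or more exceptional slopes. We also bound $\Delta$ in terms of either base orbifold and the invariant trace field of $M$.
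\end{abstract}

\maketitle

\section{Introduction}

In what follows $M$ is the compact core of an orientable hyperbolic $3$-manifold of finite volume with one cusp. A slope $\alpha$ on $\partial M$ is {\it exceptional} when the filling $M(\alpha)$ is not hyperbolic. We write $e(M)$ for the number of exceptional slopes and $\Delta(\alpha,\beta)$ for the geometric intersection number of two slopes.

There are two main conjectures about these slopes. The {\it distance conjecture} of Gordon [Go] says that exceptional slopes satisfy $\Delta(\alpha,\beta)\le 5$ unless $M$ is one of four manifolds. The {\it counting conjecture}, suggested by Gordon and formulated by Dunfield [Du], says that $e(M)\le 6$ unless $M$ is one of eleven manifolds. Lackenby and Meyerhoff [LM] proved that $\Delta(\alpha,\beta)\le 8$. Gabai, Haraway, Meyerhoff, Thurston and Yarmola [GHMTY] proved that $e(M)\le 8$ unless $M$ is the figure eight knot exterior.

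The distance conjecture has been attacked one pair of topological types at a time. When one filling is reducible or toroidal there is an essential surface to work with, and much is known; see [BCSZ], [BGZ] and the table in [Du]. When both fillings have finite fundamental group, Culler--Shalen seminorms give sharp bounds [BZ2]. Neither method applies to two small Seifert fillings with infinite fundamental group, and for these the bound recorded in [Du] is the general one of [LM]. That case is the subject of this paper.

Call $\alpha$ a {\it non-Haken Seifert slope} if $M(\alpha)$ has finite first homology and is Seifert fibred over an orbifold $S^2(p_1,p_2,p_3)$, where $p_i\ge 1$. Our main result describes the relative position of two such slopes.

\begin{thm}\label{row}
Let $\alpha$ and $\beta$ be non-Haken Seifert slopes with $\Delta=\Delta(\alpha,\beta)\ge 3$. Then their classes in $H_1(\partial M)$ can be signed so that $\alpha-\beta=\Delta\mu$ for a primitive class $\mu$, and so that all of the slopes
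$$\beta,\quad \beta+\mu,\quad \beta+2\mu,\quad \dots,\quad \beta+\Delta\mu=\alpha$$
are exceptional.
\end{thm}

The model is the row of surgeries $-3,-2,\dots,3$ on the figure eight knot. The theorem makes no assumption about closed surfaces in $M$, about its character variety, or about its other fillings. It ties the two conjectures together.

\begin{cor}\label{reduction}
Let $\alpha$ and $\beta$ be non-Haken Seifert slopes. Then $\Delta(\alpha,\beta)\le 7$, and $\Delta(\alpha,\beta)\le 5$ whenever $e(M)\le 6$. In particular, for such pairs the counting conjecture implies the distance conjecture.
\end{cor}

The method also gives a bound that uses only one of the two base orbifolds. Let $r_2(M)\ge 1$ be the number of complex places of the invariant trace field of $M$.

\begin{thm}\label{bound}
Let $\alpha$ and $\beta$ be non-Haken Seifert slopes, let $S^2(p_1,p_2,p_3)$ be the base orbifold of $M(\beta)$, and put $\Pi=(p_1-1)(p_2-1)(p_3-1)$. Then
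$$\Delta(\alpha,\beta)\le 2+\frac{\Pi}{2\,r_2(M)}.$$
If $\Pi<\max\{16,\,8r_2(M)\}$, then either $\Delta(\alpha,\beta)\le 5$ or $M$ is the figure eight knot exterior.
\end{thm}

The census manifold $m007$ attains equality, with $\Pi=4$ and $\Delta=4$ (see [Du]). The condition $\Pi<16$ holds for the Euclidean triples and for $(2,3,7)$, $(2,3,8)$, $(2,4,5)$, $(2,4,6)$ and $(3,3,4)$.

Our last result concerns cosmetic Seifert fillings, which were studied by means of seminorms in [Ra]. Let $\lambda$ denote the rational longitude of $M$.

\begin{thm}\label{cosmetic}
Let $\alpha\ne\beta$ be non-Haken Seifert slopes. If there is an orientation-preserving homeomorphism $M(\alpha)\to M(\beta)$, then $\Delta(\alpha,\lambda)=\Delta(\beta,\lambda)=1$.
\end{thm}

We do not prove the distance conjecture itself. For non-Haken Seifert slopes, a counterexample would have $\Delta\in\{6,7\}$, at least seven consecutive exceptional slopes, and two base orbifolds violating the condition in Theorem \ref{bound}. We also do not treat small Seifert fillings with infinite first homology.

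The proof compares two counts of the characters of a filling $M(\gamma)$. The number $n(\gamma)$ of complex characters is governed by the Culler--Shalen norm, as in [CGLS], [BZ1] and [BB]. The signed number $\sigma(\gamma)$ of real characters is a Casson-type invariant. Dunfield and Rasmussen [DR] showed, for small knots in $S^3$ and with the meridional trace fixed, that $SU(2)$ and $SL_2(\R)$ characters should be counted together. They passed through the reducible characters by the geometric transition of Frohman and Klassen [FK], and Section \ref{resolution} is an algebraic version of their construction. Orienting real arcs of characters by Reidemeister torsion goes back to Dubois [Db]. The adjoint torsion of a Seifert space was computed up to sign by Freed [Fr] and by Cui, Qiu and Wang [CQW].

We add two observations. First, that torsion has the same sign at every character, so $n-\sigma$ vanishes at a suitably signed Seifert slope. Second, the non-negative function $n-\sigma$ satisfies a convexity inequality.

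Section \ref{notation} fixes notation and Section \ref{closed} deals with closed surfaces in $M$. In Section \ref{resolution} we build a resolved character variety with a canonical $1$-form, and in Section \ref{seifert} we examine it at a Seifert slope. Section \ref{curve} extracts from it a curve whose real points form an oriented cycle. The convexity inequality is proved in Section \ref{counting}, and the results above are deduced in Section \ref{proofs}.

\section{Notation and Definitions}\label{notation}

We put $L=H_1(\partial M)=\pi_1(\partial M)$ and write $\gamma\cdot\delta$ for the intersection form. A slope and a primitive class representing it are denoted by the same letter. A primitive class $\gamma^*$ is {\it dual} to $\gamma$ if $|\gamma\cdot\gamma^*|=1$. Characters are $SL_2(\C)$-characters. A character is {\it central} if it takes only the values $\pm2$. We put $\kappa=|H^1(M;\Z/2)|$.

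In Sections \ref{closed}--\ref{counting}, $\alpha$ and $\beta$ are non-Haken Seifert slopes with $\Delta=\Delta(\alpha,\beta)\ge3$. Thus $M(\alpha)$ and $M(\beta)$ are irreducible and non-Haken, and $b_1(M)=1$.

A slope at distance one from both $\alpha$ and $\beta$ exists exactly when $\alpha+\beta$ or $\alpha-\beta$ is divisible by $\Delta$, and it is then the quotient. Since $\Delta$ does not divide $2\alpha$, there is at most one such slope. {\it When it exists we call it $\mu$.}

\section{Closed Surfaces and the Slope $\mu$}\label{closed}

\begin{lemma}\label{surfaces}
Neither $\alpha$ nor $\beta$ is a boundary slope. If $S$ is a closed connected essential surface in $M$, then $\mu$ exists, and an embedded annulus joins an essential curve in $S$ to a curve of slope $\mu$ in $\partial M$.
\end{lemma}

\begin{proof}
By [CGLS, Theorem 2.0.3], the filling along a boundary slope is Haken or reducible, unless some closed essential surface stays incompressible in all fillings at distance greater than one from that slope. This gives the first claim. The surface $S$ compresses in two fillings at distance greater than one, so by [Wu] there is an annulus from $S$ to $\partial M$. By [CGLS, Theorem 2.4.3] its slope is at distance at most one from $\alpha$ and from $\beta$. It is therefore $\mu$.
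\end{proof}

\begin{lemma}\label{tree}
Suppose that $\pi_1(M)$ acts on a tree without inversions and without a global fixed vertex, and that $L$ fixes a vertex. Then $\mu$ exists, and it fixes some vertex that is not fixed by $L$.
\end{lemma}

\begin{proof}
Take an equivariant map from the universal cover of $M$ to the tree that sends each boundary plane to a vertex. The preimage of the midpoints of the edges descends to a non-empty closed surface $S$. Choose the map to minimize first the sum of the squares of the genera of the components of $S$, and then their number. The components are then essential [CS], so $\mu$ exists.

Cutting an annulus given by Lemma \ref{surfaces} along $S$, we get an annulus $A$ from $\partial M$ to a component $S_0$ of $S$, with interior disjoint from $S$. A lift of $A$ shows that $\mu$ fixes an edge $e$ at the image of the boundary plane stabilized by $L$. Suppose that $L$ fixes $e$.

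The surface $S_0$ separates $M$. Let $W_1$ be the side containing $\partial M$, let $V$ be a regular neighbourhood of $A\cup\partial M$ in $W_1$, and let $W_0$ be the closure of $W_1-V$. Since $L$ fixes $e$, we can redefine the map so that it sends the lift of $V$ to the other end of $e$. This replaces $S_0$ by $\partial W_0$, which has the same genus. As $\Delta(\alpha,\mu)=1$, the $\alpha$-filling of $V$ is a solid torus meeting $W_0$ in a longitudinal annulus. Hence $W_1(\alpha)\cong W_0$. Now $S_0$ compresses in $M(\alpha)$ but not in $M$, so $\partial W_0$ compresses in $W_0$. This contradicts minimality.
\end{proof}

\section{A Resolution of the Character Variety}\label{resolution}

\subsection*{The boundary}
Let $B$ be the set of isomorphism classes of pairs $(\A,\phi)$, where $\A$ is a two-dimensional commutative unital $\C$-algebra and $\phi$ is a homomorphism from $L$ to the elements of norm one whose image spans $\A$. For primitive $\delta$ put
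$$\ell_\delta=\{\phi(\delta)=\pm1\},\qquad B_\delta=B-\ell_\delta .$$
On $B_\delta$ we have $\A=\C[X]/(X^2-tX+1)$ with $X=\phi(\delta)$, and we write
$$\phi(\gamma)=P^\delta_\gamma+Q^\delta_\gamma X .$$
If $\gamma\cdot\delta=1$, the functions $t$, $P=P^\delta_\gamma$ and $Q=Q^\delta_\gamma$ identify $B_\delta$ with the surface $P^2+tPQ+Q^2=1$. The function $t$ is a submersion, and $\nu=dQ/(2P+tQ)$ extends to a nowhere zero $1$-form along its fibres. Where $\A=\C\times\C$ and $\phi(\gamma)=(m_\gamma,m_\gamma^{-1})$, we have
\begin{equation}\label{eigen}
Q^\delta_\gamma=\frac{m_\gamma-m_\gamma^{-1}}{m_\delta-m_\delta^{-1}},\qquad
\nu=\frac{d\log m_\gamma}{m_\delta-m_\delta^{-1}} .
\end{equation}
The first formula holds for all $\gamma$.

These charts make $B$ the minimal resolution of the character variety $(\C^*)^2/\pm$ of $\partial M$. In particular $B$ is proper over that variety. Each of the four exceptional curves meets every $\ell_\gamma$. The curve $\ell_\gamma$ is a pair of affine lines. It is disjoint from $\ell_{\gamma'}$ if $\Delta(\gamma,\gamma')=1$, and both lines meet $\ell_{\gamma'}$ if $\Delta(\gamma,\gamma')\ge2$.

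\subsection*{The ambient variety}
Fix a Heegaard splitting $M=W\cup_FH$, where $W$ is $\partial M\times I$ with $g$ one-handles attached and $H$ is a handlebody. Then $\pi_1(W)=L*\langle x_1,\dots,x_g\rangle$. Choose generators $R_0,y_0,\dots,R_g,y_g$ of $\pi_1(F)$ with
\begin{equation}\label{identity}
\textstyle\prod_j[R_j,y_j]=1
\end{equation}
and such that the $R_j$ bound discs in $H$. The group $\pi_1(M)$ is the quotient of $\pi_1(W)$ by the $R_j$, and it is generated by the $y_j$.

Let $\Phi_\delta=\langle\delta,x_1,\dots,x_g\rangle$, a free group. A representation $\rho$ of $\Phi_\delta$ and a point of $B_\delta$ with $t=\tr\rho(\delta)$ determine a representation of $\pi_1(W)$, by $\rho(\gamma)=P^\delta_\gamma+Q^\delta_\gamma\rho(\delta)$. Remove the central characters from the character variety of $\Phi_\delta$, blow up the reducible characters, and let $U_\delta$ be the fibre product of the result with $B_\delta$ over the $t$-line. Over $B_\delta\cap B_{\delta'}$ the matrices $\rho(\delta)$ and $\rho(\delta')$ are affine functions of one another. So the $U_\delta$ glue to a variety $U$ with a map to $B$, and both are defined over $\mathbb Q$.

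Here are local coordinates on $U$. Near a non-central character there is a free basis $z_0,\dots,z_g$ of $\Phi_\delta$ with $\tr\rho(z_0)\ne\pm2$. Take $\rho(z_0)$ diagonal and write
$$\rho(z_i)=\begin{pmatrix}a_i&b_i\\ u\,c_i&d_i\end{pmatrix},\qquad a_id_i-u\,b_ic_i=1\qquad(1\le i\le g).$$
The vectors $(b_i)$ and $(c_i)$ are non-zero and may be rescaled independently, with $u$ scaling by the inverse of the product of the two factors. Thus $U$ is smooth of dimension $3g+1$. The irreducible characters form the set $u\ne0$, and the exceptional divisor is $u=0$.

Every $z\in\pi_1(W)$ has a matrix of the same shape, with regular entries $a(z)$, $b(z)$, $u\,c(z)$, $d(z)$. We define the subscheme $\X\subset U$ by the $3g+3$ equations
\begin{equation}\label{equations}
a(R_j)=1,\qquad b(R_j)=0,\qquad c(R_j)=0 .
\end{equation}
A point of $\X$ with $u\ne0$ gives an irreducible representation of $\pi_1(M)$. A point with $u=0$ gives two non-abelian representations
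$\rho^+=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ and
$\rho^-=\left(\begin{smallmatrix}a&0\\c&d\end{smallmatrix}\right)$.

\subsection*{The canonical form}
Let $Z_0,\dots,Z_g$ be variable matrices of the above shape near the identity, and write
$$\textstyle\prod_j[Z_j,\rho(y_j)]=\begin{pmatrix}1+uI_0&I_+\\ uI_-&*\end{pmatrix}.$$
The functions $I_0$ and $I_\pm$ are regular, because modulo $u$ the diagonal entries commute.

\begin{lemma}\label{rank}
At each point of $\X$, the derivative of $(I_0,I_+,I_-)$ with respect to the $Z_j$, taken at $Z_j=1$, has rank $3$.
\end{lemma}

\begin{proof}
If $u\ne0$, the derivative of the product is $\sum(1-\Ad\rho(y_j))\dot Z_j$. This is onto $sl_2(\C)$, since an irreducible representation has no $\Ad$-invariant vector.

Let $u=0$. Varying only the entries $b(Z_j)$ gives $\dot I_+=\sum(1-a(y_j)^2)\dot b_j$, a non-zero linear form. Varying only the entries $c(Z_j)$ gives $\dot I_+=0$ and
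$$\dot I_-=\sum(1-a(y_j)^{-2})\,\dot c_j,\qquad \dot I_0=-\sum\frac{b(y_j)}{a(y_j)}\,\dot c_j .$$
These two forms are independent because $\rho^+$ is not diagonalizable.
\end{proof}

By (\ref{identity}) and the implicit function theorem, three of the equations (\ref{equations}) are locally consequences of the others. Where $u=0$ we may discard one $b$-equation and two $c$-equations. Let $f$ be the system of $3g$ retained equations, and let $J$ be the $3\times3$ minor of the derivative in Lemma \ref{rank} corresponding to the discarded ones. Every component of $\X$ has dimension at least one.

On the part $u\ne0$ of $U_\delta$, the Haar form of $SL_2(\C)$ and $\nu$ give a volume form $\Omega_\delta$. A change of free basis affects only its sign. In our coordinates $\Omega_\delta=u^{g-1}\Omega'$, with $\Omega'$ regular and nowhere zero. At the points of $\X$ where $f$ is a submersion we define a nowhere zero $1$-form $\omega_\delta$ on $\X$ by
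$$\omega_\delta\wedge df=J\,\Omega' .$$

This is independent of the choices. Indeed, the trace-free parts of the $\rho(R_j)$, with $u$ divided out as above, form a section of a bundle $\mathcal E$ on $U_\delta$, and the derivative in Lemma \ref{rank} is a bundle map $\mathcal E\to\mathcal E'$. Where $u\ne0$, Haar forms and $\nu$ trivialize
\begin{equation}\label{line}
\det T^*U_\delta\otimes\det\mathcal E\otimes(\det\mathcal E')^{-1}.
\end{equation}
We divided $g+1$ equations and two components of the identity by $u$, and $(g-1)-(g+1)+2=0$. Hence this trivialization extends across $u=0$ without zero or pole. It is defined over $\R$, and $\omega_\delta$ is the form it induces on $\X$.

By Weyl's formula the Haar form in the variable $\rho(\delta)$ is $(m_\delta-m_\delta^{-1})^2\,d\log m_\delta$ times a form on the space of pairs of eigenlines. Together with (\ref{eigen}), this shows that $\Omega_\delta/(m_\delta-m_\delta^{-1})$ is independent of $\delta$. Therefore
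\begin{equation}\label{change}
\omega_{\delta'}=Q^\delta_{\delta'}\,\omega_\delta .
\end{equation}

\section{Characters of Seifert Fillings}\label{seifert}

Let $N$ be Seifert fibred over $S^2(p_1,p_2,p_3)$, with regular fibre $h$. Write $N$ as the union of $\Sigma\times S^1$, where $\Sigma$ is a pair of pants, and three solid tori $V_i$ with cores $f_i$. Let $\rho$ be a non-abelian representation to $SL_2(\C)$ of some group surjecting onto $\pi_1(N)$, and suppose that $\Ad\rho$ factors through $\pi_1(N)$.

The $f_i$ generate $\pi_1(N)$, and $h$ is a power of each of them. If $\Ad\rho(h)$ were non-trivial, all the $\Ad\rho(f_i)$ would lie in the unique maximal connected abelian subgroup containing it, and $\rho$ would be abelian. So $\Ad\rho$ factors through the triangle group. None of its three standard generators is killed, so $\Ad\rho(f_i)$ has eigenvalues $1,e^{\pm\sqrt{-1}\,\psi_i}$ with $\psi_i$ real and $\cos\psi_i\ne1$.

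\begin{lemma}\label{torsion}
$H^*(N;\Ad\rho)=0$. For a fixed cell structure on $N$ with ordered oriented cells, the Reidemeister torsion of $\Ad\rho$ is real and its sign is independent of $\rho$.
\end{lemma}

\begin{proof}
We have $H^0(\Sigma;\Ad\rho)=0$. So $H^1(\Sigma;\Ad\rho)$ has dimension $3$, and by duality its restriction map $\mathsf r$ to $H^1(\partial\Sigma;\Ad\rho)\cong\C^3$ is an isomorphism. Choose an invariant vector for each $f_i$, and use it to base the cohomology of $V_i$ and of $\partial V_i$. Choose any basis of $H^1(\Sigma;\Ad\rho)$, and use it to base $H^*(\Sigma\times S^1;\Ad\rho)=H^*(\Sigma;\Ad\rho)\otimes H^*(S^1)$.

Consider the Mayer--Vietoris map from the cohomology of the four pieces to that of the three tori. In degree $0$ it is the identity. In degree $1$ it has determinant $\pm p_1p_2p_3\det\mathsf r$, since classes from $\Sigma$ vanish on $h$ and $h=f_i^{p_i}$. In degree $2$ it has determinant $\pm\det\mathsf r$. Hence $N$ is acyclic.

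Since $h$ acts trivially, the complexes of $\Sigma\times S^1$ and of $\partial V_i$ consist of two copies of one complex in adjacent degrees, and have torsion $\pm1$. The torsion of $V_i$ is $\pm(2-2\cos\psi_i)^{\pm1}$. In the multiplicativity formula for torsion [Tu] the two factors $\det\mathsf r$ cancel, and we obtain
$$\pm\prod_i\Big(\frac{p_i}{2-2\cos\psi_i}\Big)^{\pm1}.$$
Each sign here, including the one in the multiplicativity formula, depends only on the cell structure and on the dimensions of the spaces involved. These do not depend on $\rho$. Changing the cell structure multiplies the torsion by a sign that is also independent of $\rho$.
\end{proof}

\begin{prop}\label{positive}
Let $\gamma$ be a non-Haken Seifert slope with base orbifold $S^2(p_1,p_2,p_3)$, let $\gamma\cdot\delta=1$, and put $P=P^\delta_\gamma$, $Q=Q^\delta_\gamma$.
\begin{enumerate}
\item Every point of $\X$ over $\ell_\gamma$ is real, and there are at most $\kappa(p_1-1)(p_2-1)(p_3-1)/4$ such points.
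\item At each of them $f$ is a submersion, $Q$ is a local coordinate on $\X$, and $d(PQ)/\omega_\delta$ is a non-zero real number. Its sign is the same at all of these points.
\end{enumerate}
\end{prop}

\begin{proof}
Put $N=M(\gamma)$. On $\ell_\gamma$ we have $Q=0$ and $P=\pm1$. The remarks above apply to the representation $\rho$, or $\rho^\pm$, attached to the point.

(1) Up to sign, the image of the representation is generated by two matrices $g_1,g_2$ covering standard generators of the triangle group. The traces of $g_1$, $g_2$ and $g_1g_2$ have the form $2\cos(\pi k_i/p_i)$ with $0<k_i<p_i$. So the character is real. It determines the point. This is clear when $u\ne0$. When $u=0$ it holds because a free group of rank two has one-dimensional $H^1$ with coefficients in a non-trivial one-dimensional module. Hence the point is real.

There are $\prod(p_i-1)$ triples of traces. Each comes from at most $\kappa$ pairs consisting of a point and a choice of signs for $g_1,g_2$, and each point admits four choices of signs. The bound follows.

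(2) Suppose first that $u\ne0$. The Heegaard splitting $W(\gamma)\cup H$ gives $N$ a cell structure with $1$-cells $\delta,x_1,\dots,x_g$, with $2$-cells $R_j$, and with a $3$-cell attached according to (\ref{identity}). Its cochain complex with coefficients in $\Ad\rho$ is
$$0\to sl_2\to sl_2^{\,g+1}\to sl_2^{\,g+1}\to sl_2\to0 .$$
The three maps are infinitesimal conjugation, the derivative of the equations along $Q=0$, and the derivative in Lemma \ref{rank}. By Lemma \ref{torsion} the complex is exact. So $f$ is a submersion and $Q$ is a coordinate on $\X$. By the definition of $\omega_\delta$, the ratio $\nu/\omega_\delta$ is a fixed multiple of the torsion of this complex, or of its inverse according to convention. At our point $\nu=dQ/2P=d(PQ)/2$, so Lemma \ref{torsion} gives the claim.

Now let $u=0$. After renumbering, normalize $c_1=1$. Passing to the entries $c_i'=uc_i$ maps a neighbourhood of our point in $U$ to the smooth variety $U^+$ of conjugacy classes of representations near $\rho^+$, with their boundary data. The previous paragraph applies unchanged to $\rho^+\in U^+$. It remains to see that this map identifies the two solution sets and the two forms.

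When $Q=u=0$ the equations $c(R_j)=0$ are linear in $c_1,\dots,c_g$. Their solutions describe lower triangular representations of the triangle group with prescribed diagonal, so they form a line. Hence the $g-1$ retained $c$-equations have invertible Jacobian with respect to $c_2,\dots,c_g$, and can be solved for these variables. In $U^+$ the corresponding equations are $u\,c(R_j)=0$. They have the same Jacobian with respect to $c_2',\dots,c_g'$, and their unique solution is $u$ times the former one. After these variables are eliminated, the remaining variables (with $c_1'=u$), equations and volume forms coincide. So do the minors $J$ at our point.
\end{proof}

\section{Ideal Points and Real Branches}\label{curve}

Put $B^\circ=B-\ell_\mu$ if $\mu$ exists, and $B^\circ=B$ otherwise. Note that $\ell_\alpha\cup\ell_\beta\subset B^\circ$. Let $\X^\circ$ be the part of $\X$ over $B^\circ$.

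Let $C$ be the smooth projective model of an irreducible curve in $\X$. A point $x\in C$ is a {\it pole} if $\tr\gamma$ has a pole at $x$ for some $\gamma\in L$. Otherwise it is {\it finite}, and has an image in $B$. At a pole, the orders of the eigenvalues $m_\gamma$ define a non-zero homomorphism $v_x:L\to\Z$, well defined up to sign, and $\tr\gamma$ has a pole of order $|v_x(\gamma)|$. The slope killed by $v_x$ is a boundary slope [CGLS, \S1.3]. So $v_x(\alpha)$ and $v_x(\beta)$ are non-zero by Lemma \ref{surfaces}.

\begin{lemma}\label{proper}
The map $\X^\circ\to B^\circ$ is proper.
\end{lemma}

\begin{proof}
Let $x\in C$ be a finite point with image in $B^\circ$. We must show that it corresponds to a point of $\X$. Since $b_1(M)=1$, a central character is not a limit of irreducible characters [B, Proposition 2.8]. Nor is it a limit of characters of non-abelian reducible representations, because the Alexander polynomial of $M$ does not vanish at $1$. As blowing up is proper, it suffices to show that the character is bounded near $x$.

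If $u\equiv0$ on $C$, this holds because the image of $L$ has finite index in $H_1(M)$ modulo torsion. Otherwise an unbounded character gives a non-trivial action of $\pi_1(M)$ on the tree of lattices at $x$ [CS], in which $L$ fixes a vertex. By Lemma \ref{tree} the slope $\mu$ exists, so $x$ maps into $B_\mu$. Then $\rho(\gamma)=P^\mu_\gamma+Q^\mu_\gamma\rho(\mu)$, with coefficients that are regular at $x$. Hence every lattice preserved by $\mu$ is preserved by $L$. This contradicts Lemma \ref{tree}.
\end{proof}

Now suppose that $C$ models a curve in $\X^\circ$ with non-constant map to $B$. Put $\|\gamma\|_C=\sum_x|v_x(\gamma)|$, summed over the poles. If $\gamma$ is primitive and $C$ does not map into $\ell_\gamma$, let $n_C(\gamma)$ be the number of finite points over $\ell_\gamma$, counted with multiplicity. On the finite points, the divisor of the rational function $Q^\alpha_\gamma$ is the pull-back of $\ell_\gamma-\ell_\alpha$. By (\ref{eigen}), its order at a pole is at least $|v_x(\alpha)|-|v_x(\gamma)|$, with equality if $v_x(\gamma)\ne0$. Hence
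\begin{equation}\label{degree}
n_C(\gamma)\le\|\gamma\|_C-s_C,\qquad\text{where } s_C=\|\alpha\|_C-n_C(\alpha),
\end{equation}
with equality if no $v_x(\gamma)$ vanishes.

\begin{lemma}\label{components}
Each irreducible component of $\X^\circ$ either lies over a single point of $B$ and a single character, or is a curve with non-constant map to $B$ along which $f$ is generically a submersion.
\end{lemma}

\begin{proof}
A component that is constant in $B$ is compact by Lemma \ref{proper}, so its character is constant. Any other component contains a curve $C$ that is non-constant in $B$. By Proposition \ref{positive} and Lemma \ref{proper}, it suffices to show that $C$ has a point over $\ell_\alpha\cup\ell_\beta$.

Suppose not. Then $C$ does not map onto an exceptional curve, so it has a pole. By (\ref{degree}), $\|\alpha\|_C=\|\beta\|_C=s_C>0$, and $\|\gamma\|_C\ge s_C$ for each primitive $\gamma$ such that $C$ does not map into $\ell_\gamma$. The parallelogram with vertices $\pm\alpha,\pm\beta$ has area $2\Delta>4$. By Minkowski's theorem its interior contains a primitive class $\gamma$, and $\|\gamma\|_C<s_C$. So $C$ maps onto a component of $\ell_\gamma$ that misses $\ell_\alpha\cup\ell_\beta$. Then $\gamma=\pm\mu$, contrary to the definition of $\X^\circ$.
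\end{proof}

Let $Y$ be the smooth projective model of the union of the components of the second kind. Complex conjugation acts on $Y$. Outside a finite set, $\omega_\delta$ orients the real points of $Y$.

\begin{lemma}\label{flux}
Let $b$ be a real point of $B^\circ\cap B_\delta$. Among the real half-branches of $Y$ at the points over $b$, the form $\omega_\delta$ orients as many inwards as outwards.
\end{lemma}

\begin{proof}
We treat one character $\chi$ at a time. The real locus $U_\R$ is a manifold of dimension $3g+1$. The set $K$ of real points of $\X$ over $(b,\chi)$ is compact. By Lemma \ref{components}, near $K$ the real locus of $\X$ consists of $K$ and the half-branches in question.

By Lemma \ref{rank}, the kernel $\mathcal K$ of $\mathcal E\to\mathcal E'$ is a bundle of rank $3g$ near $K$. Project the section of $\mathcal E$ to $\mathcal K$ using a smooth real splitting. By (\ref{identity}) and the implicit function theorem, this does not change its zero set near $K$. The trivialization of (\ref{line}) orients every transverse zero set of a section of $\mathcal K$ over $U_\R$. On the half-branches this is the orientation given by $\omega_\delta$.

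Take a compact neighbourhood of $K$ whose boundary meets the zero set transversely, once on each half-branch. Perturb the section in its interior to make it transverse. The zero set becomes a compact oriented $1$-manifold, and the signed number of its boundary points is zero.
\end{proof}

\section{Counting Non-real Characters}\label{counting}

In this section $\gamma$ is primitive and $x$ runs over the poles of $Y$. We fix a sign for each $v_x$, and put $\|\gamma\|=\sum_x|v_x(\gamma)|$ and $s=\sum_Cs_C$.

\subsection*{The complex count}
Let $Y_\gamma$ be the union of the components of $Y$ that map into $\ell_\gamma$. Let $n(\gamma)$ be the number of finite points of $Y-Y_\gamma$ over $\ell_\gamma$, with multiplicity. A component $C$ of $Y_\gamma$ has no point over $\ell_{\gamma^*}$, so $s_C=\|\gamma^*\|_C$ by (\ref{degree}). Combining this with the computation leading to (\ref{degree}), we get
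\begin{equation}\label{complex}
n(\gamma)=\sum_xw_x(\gamma)-s .
\end{equation}
Here $w_x(\gamma)=|v_x(\gamma)|$ if $v_x(\gamma)\ne0$. If $v_x(\gamma)=0$, then $w_x(\gamma)=|v_x(\gamma^*)|$ for $x\in Y_\gamma$, and $w_x(\gamma)\le0$ otherwise.

\subsection*{The real count}
A real point of $B$ has a real algebra $\A_\R$. Let $\widehat B$ be the double cover of the real locus of $B$ obtained by choosing an orientation of the line $\A_\R/\R$. On $\widehat B$, let $o(\gamma)$ be the sign of $\phi(\gamma)$ in this line. Let $\mathcal Z$ be the induced double cover of the real locus of $Y$, with a suitable finite set removed. We orient $\mathcal Z$ by $o(\delta)\omega_\delta$. This does not depend on $\delta$, by (\ref{change}). The deck transformation reverses the orientation.

Define $\Theta_\gamma:\widehat B\to[-\frac12,\frac12]$ as follows. Over $\ell_\gamma$ it is zero. Elsewhere, if $\A_\R\cong\C$, choose the isomorphism that makes $\sqrt{-1}$ positive and write $\phi(\gamma)=\pm e^{\sqrt{-1}\,\theta_\gamma}$ with $0<\theta_\gamma<\pi$. Put
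$$\Theta_\gamma=\begin{cases}\frac12-\theta_\gamma/\pi&\text{if }\A_\R\cong\C,\\[2pt] \frac12\,o(\gamma)\sign\tr\phi(\gamma)&\text{otherwise.}\end{cases}$$
This function is continuous off $\ell_\gamma$. Near $\ell_\gamma$ it is close to $\frac12o(\delta)\sign(P^\delta_\gamma Q^\delta_\gamma)$. It changes sign under the deck transformation and under $\gamma\mapsto-\gamma$. The form $d\theta_\gamma$, extended by zero outside the region $\A_\R\cong\C$, is linear in $\gamma$. So is
$$\Lambda(\gamma)=\frac1{2\pi}\int_{\mathcal Z}d\theta_\gamma .$$

Four arcs of $\mathcal Z$ abut each real point $y$ of $Y$. Let $j_y(\gamma)$ be half the sum of the limits of $\Theta_\gamma$ along them, with a plus sign for arcs leaving $y$ and a minus sign for arcs entering it. Put $j_y(\gamma)=0$ if $y$ is not real. Then $|j_y(\gamma)|\le1$, and $j_y(\gamma)=0$ on $Y_\gamma$. Integrating $d\Theta_\gamma=-d\theta_\gamma/\pi$ over $\mathcal Z$ gives $\sum_yj_y(\gamma)=\Lambda(\gamma)$. We divide this sum into four parts.

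\begin{itemize}
\item The finite points over $B^\circ-\ell_\gamma$ contribute zero, by Lemma \ref{flux}.
\item The finite points over $\ell_\gamma$ contribute a number that we call $\sigma(\gamma)$.
\item The finite points over $\ell_\mu-\ell_\gamma$ contribute a number $K(\gamma)$, which is zero if $\mu$ does not exist or $\gamma=\pm\mu$.
\item Near a real pole $x$ we have $\A_\R=\R\times\R$ and $\Theta_\gamma=\pm\frac12\sign\log|m_\gamma|$. So for every pole there is $\e_x\in\{0,\pm1\}$, independent of $\gamma$, with $j_x(\gamma)=-\e_x\sign v_x(\gamma)$ whenever $v_x(\gamma)\ne0$.
\end{itemize}

On $\ell_\mu$ the element $\pm\phi(\gamma)$ depends only on $\gamma$ modulo $\mu$. Hence, for classes dual to $\mu$,
\begin{equation}\label{K}
K(\gamma+\mu)=K(\gamma),\qquad K(-\gamma)=-K(\gamma).
\end{equation}

Define
$$D(\gamma)=n(\gamma)-\sigma(\gamma),\qquad E(\gamma)=\|\gamma\|-\Lambda(\gamma).$$
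Since $|j_y|\le1$, the number $D(\gamma)$ is at least the number of non-real finite points of $Y-Y_\gamma$ over $\ell_\gamma$. In particular $D(\gamma)\ge0$. With $d_x=w_x+j_x$, formula (\ref{complex}) gives
\begin{equation}\label{D}
D(\gamma)=\sum_xd_x(\gamma)-\Lambda(\gamma)+K(\gamma)-s,
\end{equation}
where
\begin{equation}\label{d}
d_x(\gamma)=|v_x(\gamma)-\e_x|\ \text{ if }v_x(\gamma)\ne0,\qquad
d_x(\gamma)\le|v_x(\gamma^*)|\ \text{ if }v_x(\gamma)=0 .
\end{equation}

By Proposition \ref{positive}, $\sigma(\alpha)=\pm n(\alpha)$ and $\sigma(\beta)=\pm n(\beta)$. We call a class {\it positive} if $\sigma=n$ on it. Since $\sigma$ is odd, each of our two slopes has a positive representative. If $\beta$ is positive then
\begin{equation}\label{zero}
D(\beta)=0,\qquad D(-\beta)=2n(\beta).
\end{equation}

\subsection*{Hyperbolic structures}

\begin{lemma}\label{hyperbolic}
If $M(\gamma)$ is hyperbolic, then $D(\gamma)\ge2\kappa$.
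\end{lemma}

\begin{proof}
The holonomy of $M(\gamma)$ and its complex conjugate each have $\kappa$ lifts to $SL_2(\C)$ on $\pi_1(M)$. As the invariant trace field is not real, these give $2\kappa$ distinct non-real points of $\X$ over $\ell_\gamma$. They are isolated in the preimage of $\ell_\gamma$, by Weil's local rigidity. Each lies on a component of $\X$ of positive dimension, which therefore does not map into $\ell_\gamma$ and is non-constant in $B$. This component does not map into $\ell_\mu$ either: this is clear if $\gamma=\pm\mu$ or $\Delta(\gamma,\mu)=1$, and in the remaining case the core of $M(\gamma)$ is loxodromic, so that $\mu$ has non-trivial holonomy. Thus each of our points gives a point of $Y-Y_\gamma$.
\end{proof}

\begin{lemma}\label{E}
We have $E(\gamma)>0$. If $\mu$ exists, then $E(\mu)\ge\kappa\,r_2(M)$.
\end{lemma}

\begin{proof}
For generic $\theta\in(0,\pi)$ there are $2\|\gamma\|$ points of $Y$ with $\tr\gamma=\pm2\cos\theta$. The real ones correspond bijectively to the points of $\mathcal Z$ with $\theta_\gamma=\theta$. Let $N(\theta)$ be the signed number of the latter. Then
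$$E(\gamma)=\frac1{2\pi}\int_0^\pi\big(2\|\gamma\|-N(\theta)\big)\,d\theta,$$
and the integrand is at least the number of non-real points with $\tr\gamma=\pm2\cos\theta$.

The lifts of the holonomy of $M$ and of its Galois conjugates give at least $2\kappa\,r_2(M)$ non-real points of $\X^\circ$ with $\tr\gamma=\pm2$. By Thurston's deformation theorem (see [CGLS, \S1.1]) and Galois conjugation, $\tr\gamma$ is non-constant on $Y$ near each of them. So for small $\theta$ the integrand is at least $2\kappa\,r_2(M)$, and $E(\gamma)>0$.

Let $\gamma=\mu$. Near a pole the real points of $Y$ do not have $\A_\R\cong\C$, and at a point over $\ell_\mu$ we have $\tr\mu=\pm2$. So Lemma \ref{flux} shows that $N(\theta)$ is independent of $\theta$, which gives the second claim.
\end{proof}

\subsection*{Convexity}

\begin{prop}\label{convex}
Give $\alpha$ and $\beta$ arbitrary signs. Let $\gamma=a\alpha+b\beta$ be primitive, with $a,b>0$ and $a+b\le1$. If $\mu$ exists, assume either that $\gamma=\pm\mu$, or that $\alpha-\beta=\pm\Delta\mu$ and $a+b=1$. Then
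$$aD(\alpha)+bD(\beta)\ \ge\ (a+b)D(\gamma)+(1-a-b)E(\gamma).$$
\end{prop}

\begin{proof}
Substitute (\ref{D}). The terms in $s$ cancel, and so do those in $\Lambda$. If $\gamma=\pm\mu$, then $\alpha+\beta=\Delta\gamma$ and $a=b$, and $K(\alpha)+K(\beta)=0=K(\gamma)$ by (\ref{K}). In the other case allowed when $\mu$ exists, $K(\alpha)=K(\beta)=K(\gamma)$. So the terms in $K$ cancel as well. It remains to show that at each pole
\begin{equation}\label{local}
a\,d_x(\alpha)+b\,d_x(\beta)\ge(a+b)\,d_x(\gamma)+(1-a-b)\,|v_x(\gamma)| .
\end{equation}
We drop the subscript $x$. We may change the signs of $v$ and $\e$ simultaneously.

If $v(\gamma)>0$, the right side of (\ref{local}) equals $v(\gamma)-(a+b)\e$. The left side is at least $a(v(\alpha)-\e)+b(v(\beta)-\e)$, which is the same number.

If $v(\gamma)=0$, put $k=\Delta(\alpha,\gamma)=b\Delta$, $l=\Delta(\beta,\gamma)=a\Delta$ and $w=|v(\gamma^*)|\ge1$. We may assume that $v(\alpha)=kw$ and $v(\beta)=-lw$. Then $\Delta$ times the left side is
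$$l(kw-\e)+k(lw+\e)\ \ge\ (2kl-|k-l|)\,w\ \ge\ (k+l)\,w .$$
By (\ref{d}), this is at least $\Delta$ times the right side.
\end{proof}

\section{Proofs of the Theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{row}]
Choose positive classes $\alpha$ and $\beta$, so that $D(\alpha)=D(\beta)=0$. Suppose that $\alpha-\beta$ is not divisible by $\Delta$. Its divisibility is then a proper divisor $k$ of $\Delta$. By Pick's formula the triangle with vertices $0,\alpha,\beta$ has $(\Delta-k)/2>0$ interior lattice points. Let $\gamma$ be a primitive one. If $\mu$ exists, then $\alpha+\beta=\pm\Delta\mu$, and we take $\gamma=(\alpha+\beta)/\Delta$. Proposition \ref{convex} applies with $a+b<1$ and gives $E(\gamma)\le0$. This contradicts Lemma \ref{E}.

So $\alpha-\beta=\Delta\mu$. For $0<k<\Delta$, Proposition \ref{convex} with $a+b=1$ gives $D(\beta+k\mu)=0$. By Lemma \ref{hyperbolic}, $M(\beta+k\mu)$ is not hyperbolic.
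\end{proof}

\begin{proof}[Proof of Corollary \ref{reduction}]
If $\Delta\ge3$, Theorem \ref{row} gives $e(M)\ge\Delta+1$. If $\Delta\ge8$, then $M$ is the figure eight knot exterior by [GHMTY]. But the Seifert slopes of that knot are $\infty,\pm1,\pm2,\pm3$, which are at distance at most $6$ from one another. The last assertion follows because the distance conjecture holds for the eleven manifolds [Du].
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
We may assume that $\Delta\ge3$. Take $\alpha$ and $\beta$ positive, so that $\alpha-\beta=\Delta\mu$. Apply Proposition \ref{convex} to $\alpha$ and $-\beta$, with $\gamma=\mu$ and $a=b=1/\Delta$. By (\ref{zero}) and Proposition \ref{positive}(1),
\begin{equation}\label{key}
2D(\mu)+(\Delta-2)E(\mu)\le2n(\beta)\le\kappa\Pi/2 .
\end{equation}
Lemma \ref{E} now gives the first claim. It also gives $\Delta\le5$ when $\Pi<8r_2(M)$.

Suppose that $\Pi<16$ and $\Delta\ge6$. Since $E(\mu)\ge\kappa$, inequality (\ref{key}) shows that $D(\mu)<2\kappa$ and $E(\mu)<2\kappa$. By (\ref{d}) we have $d_x(\alpha+\mu)\le d_x(\alpha)+|v_x(\mu)|$ at every pole. So (\ref{K}) and (\ref{D}) give
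$$D(\alpha+\mu)\le D(\alpha)+E(\mu)<2\kappa .$$
By Lemma \ref{hyperbolic}, both $\mu$ and $\alpha+\mu$ are exceptional. With Theorem \ref{row} this gives $e(M)\ge\Delta+3\ge9$, so $M$ is the figure eight knot exterior [GHMTY].
\end{proof}

\begin{proof}[Proof of Theorem \ref{cosmetic}]
The order of $H_1(M(\gamma))$ is a fixed multiple of $\Delta(\gamma,\lambda)$. So we can sign $\alpha$ and $\beta$ so that $\alpha\cdot\lambda=\beta\cdot\lambda=p>0$. Then $\alpha-\beta=k\lambda$ and $\Delta=p|k|$. If $\Delta=1$ then $p=1$. If $\Delta=2$ then $\alpha\equiv\beta$ modulo $2$, so $k$ is even and again $p=1$.

Let $\Delta\ge3$. Consider the cell structure on $M(\gamma)$ used in Proposition \ref{positive}. The determinant of its integral boundary map $C_2\to C_1$ is a linear function of $\gamma$ vanishing at $\lambda$. Turaev's sign-refined torsion [Tu] of the three-dimensional representation $\Ad\rho$ is the cellular torsion multiplied by the sign of this determinant, up to a fixed sign. It is invariant under orientation-preserving homeomorphisms, and by Lemma \ref{torsion} its sign does not depend on $\rho$. Hence the sign in Proposition \ref{positive}(2) is the same for $\alpha$ and for $\beta$, provided both have points over them. If one of them has none, then both of its classes are positive.

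In either case, after possibly negating both classes, $\alpha$ and $\beta$ are positive. The proof of Theorem \ref{row} shows that $k\lambda$ is divisible by $\Delta=p|k|$. So $p=1$.
\end{proof}

\vspace{6mm}
\noindent{\large\bf References}
\medskip

{\small\parindent=0pt\parskip=3pt

[BB] L. Ben Abdelghani and S. Boyer, {\it A calculation of the Culler--Shalen seminorms associated to small Seifert Dehn fillings}, Proc. London Math. Soc. {\bf 83} (2001), 235--256.

[B] S. Boyer, {\it On the local structure of $SL(2,\C)$-character varieties at reducible characters}, Topology Appl. {\bf 121} (2002), 383--413.

[BCSZ] S. Boyer, M. Culler, P. Shalen and X. Zhang, {\it Characteristic subsurfaces, character varieties and Dehn fillings}, Geom. Topol. {\bf 12} (2008), 233--297.

[BGZ] S. Boyer, C. McA. Gordon and X. Zhang, {\it Dehn fillings of knot manifolds containing essential twice-punctured tori}, arXiv:2004.04219.

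[BZ1] S. Boyer and X. Zhang, {\it On Culler--Shalen seminorms and Dehn filling}, Ann. of Math. {\bf 148} (1998), 737--801.

[BZ2] ---, {\it A proof of the finite filling conjecture}, J. Diff. Geom. {\bf 59} (2001), 87--176.

[CQW] S. X. Cui, Y. Qiu and Z. Wang, {\it From three dimensional manifolds to modular tensor categories}, arXiv:2101.01674.

[CGLS] M. Culler, C. McA. Gordon, J. Luecke and P. Shalen, {\it Dehn surgery on knots}, Ann. of Math. {\bf 125} (1987), 237--300.

[CS] M. Culler and P. Shalen, {\it Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. {\bf 117} (1983), 109--146.

[Db] J. Dubois, {\it A volume form on the $SU(2)$-representation space of knot groups}, Algebr. Geom. Topol. {\bf 6} (2006), 373--404.

[Du] N. Dunfield, {\it A census of exceptional Dehn fillings}, arXiv:1812.11940.

[DR] N. Dunfield and J. Rasmussen, {\it A unified Casson--Lin invariant for the real forms of $SL(2)$}, arXiv:2209.03382.

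[Fr] D. Freed, {\it Reidemeister torsion, spectral sequences, and Brieskorn spheres}, J. Reine Angew. Math. {\bf 429} (1992), 75--89.

[FK] C. Frohman and E. Klassen, {\it Deforming representations of knot groups in $SU(2)$}, Comment. Math. Helv. {\bf 66} (1991), 340--361.

[GHMTY] D. Gabai, R. Haraway, R. Meyerhoff, N. Thurston and A. Yarmola, {\it Hyperbolic $3$-manifolds of low cusp volume}, arXiv:2109.14570.

[Go] C. McA. Gordon, {\it Dehn filling: a survey}, in Knot Theory (Warsaw, 1995), Banach Center Publ. {\bf 42} (1998), 129--144.

[LM] M. Lackenby and R. Meyerhoff, {\it The maximal number of exceptional Dehn surgeries}, Invent. Math. {\bf 191} (2013), 341--382.

[Ra] H. C. Ravelomanana, {\it $PSL_2(\C)$-character varieties and Seifert fibered cosmetic surgeries}, arXiv:1701.07384.

[Tu] V. Turaev, {\it Introduction to Combinatorial Torsions}, Birkh\"auser, Basel, 2001.

[Wu] Y.-Q. Wu, {\it Incompressibility of surfaces in surgered $3$-manifolds}, Topology {\bf 31} (1992), 271--279.
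}

\end{document}
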